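\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\newcommand{\Pf}{\noindent{\em Proof}. }
\newcommand{\EPf}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{{\bf e}}
\newcommand{\n}{\mathfrak n}
\newcommand{\CO}{\mathcal O}
\newcommand{\Hom}{\mathop{\rm Hom}\nolimits}
\newcommand{\rk}{\mathop{\rm rk}\nolimits}
\newcommand{\br}{\mathop{\rm br}\nolimits}

\title{Deformation of group laws and the isomorphism problem\\
for $C^*$-algebras of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct non-isomorphic finitely generated torsion-free nilpotent groups
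with isomorphic group $C^*$-algebras. Torsion-free groups, even nilpotent ones,
are therefore not all $C^*$-superrigid. The examples come in arbitrarily large
finite families and have nilpotency class three, the smallest class allowed by
a theorem of Eckhardt and Raum. We also obtain a torsion-free pair of Hirsch
length $18$ in which both groups have a subgroup of class two and index eight.
The isomorphisms are conjugations by a multiplier in the partial Fourier
transform along a normal Abelian subgroup. This multiplier is a theta function
with unitary values.
\end{abstract}

\section{Admissible multipliers on group $C^*$-algebras}

\subsection{Fourier multipliers in the Abelian case}

For a torsion-free Abelian group $Z$, the Fourier transform identifies $C^*(Z)$
with $C(\widehat Z)$, and $Z$ reappears as the group of connected components of
the unitary group \cite{Sc}. A discrete group $G$ is called
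{\bf $C^*$-superrigid} if $C^*_r(G)\cong C^*_r(G')$ implies $G\cong G'$. Finite
Abelian groups show that torsion can destroy this property. The isomorphism
problem asks whether every torsion-free group has it (see \cite{ER}).

Positive answers are known for certain amalgamated free products \cite{CI} and
for free nilpotent groups \cite{Om}. The closest earlier work is that of
Eckhardt and Raum \cite{ER}. They prove that the $C^*$-algebra of a finitely
generated torsion-free nilpotent group determines the nilpotency class and the
successive quotients of the upper central series, and that it determines the
group when the class is two. As far as we know, the problem has remained open
for nilpotent groups of higher class, and more generally for polycyclic groups.
Theorems \ref{VIRT} and \ref{MAIN} below answer it in the negative.

\vspace{2mm}

\noindent Our method resembles Bieliavsky's construction of invariant products
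on the affine group \cite{Bi}. He transports Weyl's product by an operator
which, after a partial Fourier transform along the normal subgroup, consists of
a change of variable and a multiplier $\Theta$. The multiplier leaves the
algebra unchanged up to isomorphism, while it modifies the kernel of the product
by a coboundary.

We apply a Fourier multiplier to the convolution product of a semi-direct product
$Z\rtimes\Phi$, where $Z$ is a lattice. Conjugation by $\Theta$ multiplies the
unitary attached to $\phi\in\Phi$ by the coboundary
$\Theta\,\phi(\Theta)^{-1}$. Suppose that $\Theta$ transforms like a theta
function on the torus $\widehat Z$. The coboundary is then single-valued only up
to the square root of a character, and these square roots define a new group
law. A scalar theta function cannot be used in this way, because it has zeros.
The zeros can however be removed when $Z$ is central in a sufficiently
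non-commutative group. This motivates the definitions below.

\subsection{The partial Fourier transform}

All groups are countable and $C^*(G)$ is the full group $C^*$-algebra. It
agrees with the reduced one in our examples, which are amenable. We write
$\e(s):=e^{2\pi is}$ and $[x,y]:=xyx^{-1}y^{-1}$. For invertible elements of a
unital $C^*$-algebra, $u\simeq v$ means that they are joined by a path of
invertible elements. If $u$ and $v$ are unitary, the path can be taken unitary.

Let $P$ be a group and let $Z\cong\Z^{2n}$ be a central subgroup, written
additively. Set
\begin{equation*}
A:=C^*(P)\;,\qquad V:=\Hom(Z,\R)\;,\qquad Z^\vee:=\Hom(Z,\Z)\;.
\end{equation*}
For $\xi\in V$, let $A_\xi$ be the quotient of $A$ by the relations
$z=\e(\xi(z))$, $z\in Z$. It depends only on $\xi$ modulo $Z^\vee$. The
{\bf partial Fourier transform} of $a\in A$ is the family of its images
$a(\xi)\in A_\xi$. As for any $C(X)$-algebra, the function
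$\xi\mapsto\|a(\xi)\|$ is upper semicontinuous and its supremum is $\|a\|$
\cite[Appendix C]{Wi}.

\begin{dfn}
A {\bf section} is a family $w(\xi)\in A_\xi$, $\xi\in V$, such that for all
$\xi_0\in V$ and $\delta>0$ there is $a\in A$ with $\|w(\xi)-a(\xi)\|<\delta$
for $\xi$ near $\xi_0$.
\end{dfn}

Sections form a $*$-algebra containing $A$ and the continuous scalar functions
on $V$.

\begin{lem}\label{PER}
The $Z^\vee$-periodic sections are exactly the elements of $A$.
\end{lem}
\Pf
A partition of unity on the torus $V/Z^\vee$ lies in $C^*(Z)\subset A$. Using
one to glue local approximations, we see that a periodic section is a uniform
limit of elements of $A$. These form a Cauchy sequence in $A$, because
$\|a\|=\sup_\xi\|a(\xi)\|$.
\EPf

An automorphism $\phi$ of $P$ with $\phi(Z)=Z$ induces isomorphisms
$A_{\xi\circ\phi}\to A_\xi$. The formula
\begin{equation*}
\phi(w)(\xi):=\phi\big(w(\xi\circ\phi)\big)
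\end{equation*}
therefore extends the action of such automorphisms from $A$ to all sections.

\subsection{Admissibility}

Fix a basis $z_1,\dots,z_n,t_1,\dots,t_n$ of $Z$ and define, on $V$,
\begin{equation}\label{FORMS}
\Lambda(\xi,\xi'):=\sum_i\big(\xi(z_i)\xi'(t_i)-\xi'(z_i)\xi(t_i)\big)\;,
\qquad q(\xi):=\sum_i\xi(z_i)\xi(t_i)\;.
\end{equation}
For $k,k'\in Z^\vee$ one has
\begin{equation}\label{QUAD}
q(k+k')\equiv q(k)+q(k')+\Lambda(k,k')\pmod 2\;.
\end{equation}

\begin{dfn}
An {\bf admissible multiplier} is a section $\Theta$ with unitary values such
that
\begin{equation}\label{ADM}
\Theta(\xi+k)=(-1)^{q(k)}\,\e\big(\tfrac12\Lambda(\xi,k)\big)\,\Theta(\xi)
\qquad(\xi\in V,\ k\in Z^\vee)\;.
\end{equation}
\end{dfn}

\begin{prop}\label{EXIST}
Assume that for each $i$ there is $\eta_i\in\R$ such that $z_i\simeq1$ in the
quotient of $A$ by the relation $t_i=\e(\eta_i)$. Then an admissible multiplier
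exists.
\end{prop}
\Pf
Fix $i$. In the quotient, $z_i$ is a product of exponentials of skew-adjoint
elements. Lifting these gives a path of unitaries $v_s\in A$, $0\le s\le1$, with
$v_0=1$ and $v_1(\xi)=\e(\xi(z_i))$ whenever $\xi(t_i)\in\eta_i+\Z$. Set
\begin{equation*}
w_i(\xi):=\e(m\,\xi(z_i))\;v_s(\xi)\;,\qquad\mbox{where }\
\xi(t_i)=\eta_i+m+s\,,\ \ m\in\Z\,,\ \ 0\le s<1\;.
\end{equation*}
Near a point with $\xi(t_i)=\eta_i+m+s$ and $0<s<1$, this family is approximated
by $z_i^mv_s$. Near a point with $\xi(t_i)=\eta_i+m$ it is approximated by
$z_i^m$, since $\|(v_1-z_i)(\xi)\|$ is upper semicontinuous and vanishes there.
Thus $w_i$ is a unitary section. It satisfies
$w_i(\xi+k)=\e(k(t_i)\xi(z_i))\,w_i(\xi)$. Since
\begin{equation*}
q(\xi+k)=q(\xi)+q(k)+\sum_i\big(\xi(z_i)k(t_i)+k(z_i)\xi(t_i)\big)\;,
\end{equation*}
the section $\Theta:=\e(-q/2)\,w_1\cdots w_n$ satisfies (\ref{ADM}).
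\EPf

\section{Null-homotopic commutators}

We now give two ways of meeting the hypothesis of Proposition \ref{EXIST}. A
commutator always becomes null-homotopic in $2\times2$ matrices, by Whitehead's
lemma. We need the homotopy in the algebra itself, and a rotation algebra will
provide the room for it.

Fix an irrational $\eta$. Let $R$ be the universal $C^*$-algebra generated by
unitaries $a,b$ with $bab^{-1}=\e(\eta)a$. For an open arc $I\subset\T$, let
$R_I$ be the hereditary subalgebra generated by the $f(a)$, $f\in C_0(I)$. We
give $\T$ total length one. The following facts are classical.

\begin{thm}\label{ROT}
\begin{enumerate}
\item[(i)] {\rm\cite{PV,Ri1}} The trace of $R$ maps $K_0(R)$ isomorphically onto
$\Z+\Z\eta$.
\item[(ii)] {\rm\cite{Ri1}} If $s\in\Z+\Z\eta$ is positive and $I$ has length
greater than $2s$, the Powers--Rieffel construction gives a projection of trace
$s$ in $R_I$.
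\item[(iii)] {\rm\cite{Ri2}} The natural map $\pi_1(U(R))\to K_0(R)$ is an
isomorphism. For a projection $p$, it sends the loop
$\lambda\mapsto\lambda p+1-p$, $\lambda\in\T$, to $[p]$.
\end{enumerate}
\end{thm}

\begin{lem}\label{LOOP}
For every non-empty open arc $I$, the loop $\zeta(\lambda):=\lambda\cdot1$ in
$U(R)$ is homotopic, with fixed base point, to a loop $\zeta_I$ with values in
$1+R_I$.
\end{lem}
\Pf
The dense subgroup $\Z+\Z\eta$ of $\R$ is generated by its elements in any
interval $(0,\delta)$. By (i) and (ii) we can therefore write
$[1]=\sum_jm_j[p_j]$ with integers $m_j$ and projections $p_j\in R_I$. By (iii)
we may take $\zeta_I(\lambda):=\prod_j(\lambda^{m_j}p_j+1-p_j)$.
\EPf

\begin{prop}\label{TWO}
Let $a,b,x,y\in P$. Assume that $t:=[b,a]$ is central and that $x$ and $y$
commute with $a$ and $b$. Then $[x,y]\simeq1$ in the quotient $B$ of $C^*(P)$ by
the relation $t=\e(\eta)$.
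\end{prop}
\Pf
The elements $a,b$ define a homomorphism $R\to B$ whose range commutes with $x$
and $y$. Substituting $x$ or $y$ for $\lambda$ thus gives two homomorphisms
$C(\T)\otimes R\to B$. Choose disjoint arcs $I$ and $I'$. By Lemma \ref{LOOP},
$x\simeq\zeta_I(x)$ and $y\simeq\zeta_{I'}(y)$. Since $R_IR_{I'}=0$, the
elements $\zeta_I(x)-1$ and $\zeta_{I'}(y)-1$ have product zero in either order.
Hence $[x,y]\simeq[\zeta_I(x),\zeta_{I'}(y)]=1$.
\EPf

The next lemma is the usual rotation argument.

\begin{lem}\label{WH}
Let $\psi$ be a non-invertible positive element of a unital $C^*$-algebra $B$,
and set $C:=\overline{\psi B\psi}$. Let $v\in B$ be a unitary with
$\psi\cdot v\psi v^*=0$. Then $u\simeq vuv^*$ for every invertible $u\in1+C$.
\end{lem}
\Pf
We have $CvC=Cv^*C=0$, so $(c_{ij})_{i,j=0,1}\mapsto\sum v^ic_{ij}v^{-j}$ is a
$*$-homomorphism $M_2(C)\to B$. Conjugation by rotations joins
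${\rm diag}(u,1)$ to ${\rm diag}(1,u)$ through invertible elements of
$1+M_2(C)$. The image of this path joins $u$ to $vuv^*$.
\EPf

\begin{prop}\label{THREE}
Let $a,b,x\in P$. Assume that $y:=[b,a]$ commutes with $a$ and $b$, and that $x$
commutes with $a$. Then $[x,y]\simeq1$ in $C^*(P)$.
\end{prop}
\Pf
We first deform $y$ to an element with small support. Let $D$ be the
$C^*$-algebra of the discrete Heisenberg group on the generators $a,b$. It maps
to $C^*(P)$, and its quotient by the ideal $D_0$ generated by $y-\e(\eta)$ is
$R$. Choose an arc $I$ whose closure is disjoint from that of $\e(\eta)I$. Define
$D_I\subset D$ in the same way as $R_I$; it maps onto $R_I$.

Write $SB:=C_0(0,1)\otimes B$, and regard based loops in $U(R)$ as elements of
$1+SR$. By Lemma \ref{LOOP},
\begin{equation*}
\zeta_I=\zeta\,e^{ih_1}\cdots e^{ih_m}
\end{equation*}
with self-adjoint $h_j\in SR$. Lift the $h_j$ to self-adjoint
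$\tilde h_j\in SD$, and lift $\zeta_I$ to $\tilde\zeta_I\in1+SD_I$. Then
\begin{equation*}
\rho:=\tilde\zeta_I-\zeta\,e^{i\tilde h_1}\cdots e^{i\tilde h_m}\in SD_0\;.
\end{equation*}
For small $\epsilon>0$ let $J$ be the arc $\{\e(\eta+\epsilon s):0<s<1\}$. For
$g\in C_0(0,1)$ define $g_\epsilon\in C_0(J)$ by
$g_\epsilon(\e(\eta+\epsilon s)):=g(s)$. Since $y$ is central in $D$, the formula
\begin{equation*}
\kappa_\epsilon(g\otimes c):=g_\epsilon(y)\,c
\end{equation*}
defines a $*$-homomorphism $SD\to D$, which we extend unitally. As
$\epsilon\to0$ we have $\|g_\epsilon(y)(y-\e(\eta))\|\to0$, so $\kappa_\epsilon$
tends to zero pointwise on $SD_0$.

Fix $\epsilon$ such that $\|\kappa_\epsilon(\rho)\|<1$ and $I\cap JI=\emptyset$,
and put $u:=\kappa_\epsilon(\tilde\zeta_I)$. This element is at distance less
than one from a unitary homotopic to $\kappa_\epsilon(\zeta)$. The latter is
obtained by applying to $y$ a map $\T\to\T$ of degree one. Hence $u$ is
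invertible and $u\simeq y$.

We now work in $C^*(P)$. Choose non-negative functions $f,g\in C(\T)$ which are
non-zero exactly on $I$ and on $J$ respectively, and set $\psi:=f(a)g(y)$. By
construction $u\in1+\overline{\psi\,C^*(P)\,\psi}$. Moreover,
\begin{equation*}
b\psi b^{-1}=f(ya)g(y)\;,\qquad x\psi x^{-1}=g(xyx^{-1})f(a)\;,
\end{equation*}
and $f(a)f(ya)g(y)=0$ because $I\cap JI=\emptyset$. Thus $b\psi b^{-1}$ is
orthogonal to both $\psi$ and $x\psi x^{-1}$. Two applications of Lemma \ref{WH}
give
\begin{equation*}
y\simeq u\simeq bub^{-1}\simeq xux^{-1}\simeq xyx^{-1}\;,
\end{equation*}
that is, $[x,y]\simeq1$.
\EPf

\section{Deformed group laws}

\subsection{The deformation formula}

Let a group $\Phi$ act on $P$ by automorphisms which preserve $Z$ and the form
$\Lambda$. By (\ref{QUAD}), the function $k\mapsto q(k\circ\phi)-q(k)$ is
additive modulo $2$ on $Z^\vee$. We may therefore choose $d_\phi\in Z$ with
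\begin{equation}\label{DPHI}
q(k\circ\phi)\equiv q(k)+k(d_\phi)\pmod 2\qquad(k\in Z^\vee)\;.
\end{equation}
We make the choice depend only on $\phi|_Z$, and we take $d_\phi=0$ when
$\phi|_Z$ is the identity. Equation (\ref{DPHI}) implies
$d_{\phi\psi}\equiv d_\phi+\phi\,d_\psi$ modulo $2Z$. Hence
\begin{equation*}
\omega(\phi,\psi):=\tfrac12\,(d_\phi+\phi\,d_\psi-d_{\phi\psi})
\end{equation*}
is a normalized $2$-cocycle with values in $Z$.

\begin{dfn}
The {\bf deformed group} $P\rtimes_\omega\Phi$ is the set $P\times\Phi$ with the
law
\begin{equation*}
(p,\phi)\,(p',\psi):=\big(p\,\phi(p')\,\omega(\phi,\psi)\,,\,\phi\psi\big)\;.
\end{equation*}
\end{dfn}

\begin{thm}\label{DEF}
If an admissible multiplier exists then, for every $\Phi$ as above,
\begin{equation*}
C^*(P\rtimes_\omega\Phi)\;\cong\;C^*(P\rtimes\Phi)\;.
\end{equation*}
\end{thm}
\Pf
Let $\Theta$ be admissible. For $a\in A$, the sections $\Theta a\Theta^*$ and
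$\Theta^*a\Theta$ are periodic. By Lemma \ref{PER}, $T(a):=\Theta a\Theta^*$
defines an automorphism of $A$, and it fixes $Z$ pointwise.

For $u\in\frac12Z$, let $\chi_u$ be the scalar section $\xi\mapsto\e(\xi(u))$.
Then $\phi(\chi_u)=\chi_{\phi u}$, and $\chi_u$ is the unitary $u$ when $u\in Z$.
Set
\begin{equation*}
c_\phi:=\chi_{d_\phi/2}\;\Theta\;\phi(\Theta)^*\;,\qquad
c'_\phi:=\chi_{-d_\phi/2}\;\Theta^*\,\phi(\Theta)\;.
\end{equation*}
Since $\Lambda$ is invariant, $\phi(\Theta)$ satisfies (\ref{ADM}) with
$q(k\circ\phi)$ in place of $q(k)$. Translation by $k$ therefore multiplies both
$c_\phi$ and $c'_\phi$ by $(-1)^{k(d_\phi)+q(k)+q(k\circ\phi)}$, which is $1$ by
(\ref{DPHI}). So they are unitaries of $A$. Directly from the definitions, one
has $T(c'_\phi)=c_\phi^*$ and
\begin{align*}
c_\phi\,\phi(T(a))&=T(\phi(a))\,c_\phi\;,&
c_\phi\,\phi(c_\psi)&=\omega(\phi,\psi)\,c_{\phi\psi}\;,\\
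c'_\phi\,\phi(T^{-1}(a))&=T^{-1}(\phi(a))\,c'_\phi\;,&
c'_\phi\,\phi(c'_\psi)&=\omega(\phi,\psi)^{-1}c'_{\phi\psi}\;.
\end{align*}
Let $u_\phi$ and $u'_\phi$ be the unitaries given by $(1,\phi)$ in
$C^*(P\rtimes\Phi)$ and in $C^*(P\rtimes_\omega\Phi)$. Both implement $\phi$ on
$A$, while $u_\phi u_\psi=u_{\phi\psi}$ and
$u'_\phi u'_\psi=\omega(\phi,\psi)u'_{\phi\psi}$. The two lines above thus say
that
\begin{equation*}
\pi(p\,u'_\phi):=T(p)\,c_\phi\,u_\phi\qquad\mbox{and}\qquad
\pi'(p\,u_\phi):=T^{-1}(p)\,c'_\phi\,u'_\phi
\end{equation*}
are unitary representations of $P\rtimes_\omega\Phi$ and of $P\rtimes\Phi$
respectively. They extend to $*$-homomorphisms between the two group
$C^*$-algebras, which restrict to $T$ and $T^{-1}$ on $A$. Finally,
$\pi\pi'(u_\phi)=T(c'_\phi)c_\phi u_\phi=u_\phi$ and
$\pi'\pi(u'_\phi)=T^{-1}(c_\phi)c'_\phi u'_\phi=u'_\phi$. So $\pi$ and $\pi'$
are mutually inverse.
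\EPf

\begin{rmk}
{\rm The cocycle $d$ is the classical one describing the action of the
symplectic group on theta characteristics. The associated extension is of the
kind found in Weil's pseudo-symplectic group \cite{We}, which Etingof and Gelaki
used to construct finite groups with the same tensor category of
representations \cite{EG}. The last step of the proof is the standard
isomorphism for exterior equivalent twisted actions \cite{PR}.}
\end{rmk}

The following lemma will distinguish the two group laws.

\begin{lem}\label{SPLIT}
Let $M\subset P$ be a $\Phi$-invariant Abelian subgroup which contains $Z$ as a
direct summand of $\Phi$-modules. If the extension $M\rtimes_\omega\Phi\to\Phi$
splits, then there is a map $\ell:\Phi\to Z$ such that
\begin{equation}\label{LIFT}
\ell_{\phi\psi}=\ell_\phi+\phi\,\ell_\psi\qquad\mbox{and}\qquad
\ell_\phi\equiv d_\phi\pmod{2Z}\;.
\end{equation}
\end{lem}
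\Pf
A splitting $\phi\mapsto(m_\phi,\phi)$ satisfies
$m_{\phi\psi}=m_\phi+\phi\,m_\psi+\omega(\phi,\psi)$. Let ${\rm pr}:M\to Z$ be an
equivariant projection and take $\ell_\phi:=d_\phi+2\,{\rm pr}(m_\phi)$.
\EPf

\subsection{Finite extensions of groups of class two}

Let $\CO$ be the lattice of Hurwitz quaternions, spanned by
$1,{\bf i},{\bf j}$ and $\varpi:=\frac12(1+{\bf i}+{\bf j}+{\bf k})$. Take
$Z:=\Hom(\CO,\Z)$, so that $Z^\vee=\CO$. With $(\cdot\,|\,\cdot)$ the Euclidean
scalar product, set
\begin{equation*}
\Lambda(k,k'):=\big(k\,({\bf i}+{\bf j})\,\big|\,k'\big)\;.
\end{equation*}
This form is alternating. The lattice $\CO({\bf i}+{\bf j})$ consists of the
integer vectors with even coordinate sum, and this is the lattice dual to $\CO$.
Hence $\Lambda$ is integral and unimodular, and it has the form (\ref{FORMS}) in
a suitable basis of $Z$. It is invariant under the action
$k\circ\phi:=\phi^{-1}k$ of the quaternion group $Q_8$.

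\begin{lem}\label{QUAT}
For this action of $Q_8$, no map $\ell$ satisfies {\rm(\ref{LIFT})}.
\end{lem}
\Pf
Suppose that $\ell$ exists. Averaging over the finite group gives
$u\in Z\otimes\Q$ with $\ell_\phi=\phi u-u$. By (\ref{DPHI}), the function
$\sigma(k):=(-1)^{q(k)}\e(-k(u)/2)$ on $\CO$ is $Q_8$-invariant. By (\ref{QUAD}),
\begin{equation*}
\sigma(k+k')=(-1)^{\Lambda(k,k')}\,\sigma(k)\,\sigma(k')\;.
\end{equation*}
In particular $\sigma(1)\sigma({\bf j})=\sigma(1)\sigma(-1)=1$. Since
$\Lambda(1,{\bf j})=1$, we get $\sigma(1+{\bf j})=-1$. On the other hand,
$\varpi=(1+{\bf j})+{\bf i}\varpi$ and
\begin{equation*}
\Lambda(1+{\bf j},{\bf i}\varpi)=\Lambda(1+{\bf j},\varpi)
=(-1+{\bf i}+{\bf j}-{\bf k}\,|\,\varpi)=0\;.
\end{equation*}
Since $\sigma({\bf i}\varpi)=\sigma(\varpi)$, this gives $\sigma(1+{\bf j})=1$, a
contradiction.
\EPf

\begin{thm}\label{VIRT}
There are two non-isomorphic torsion-free polycyclic groups of Hirsch length
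$18$ with isomorphic $C^*$-algebras. Each contains a nilpotent subgroup of class
two and index eight.
\end{thm}
\Pf
Let $M:=Z\oplus Z\oplus Z$ and identify $Z$ with the first summand. Let
$P:=M\rtimes\Z^2$, where the generators of $\Z^2$ act by
\begin{equation*}
g_1(u,v,v'):=(u+v,v,v')\;,\qquad g_2(u,v,v'):=(u+v',v,v')\;.
\end{equation*}
The group $P$ is torsion-free of class two and its centre is $Z$. We have
$z_i=[g_1,(0,z_i,0)]$ and $t_i=[g_2,(0,0,t_i)]$, and the entries of the first
commutator commute with those of the second. By Propositions \ref{TWO} and
\ref{EXIST}, an admissible multiplier exists. Let $Q_8$ act on $P$, diagonally on
$M$ and trivially on $\Z^2$.

To avoid torsion we replace $Q_8$ by an extension. Let $K_0\cong\Z^4$ be the
$Q_8$-module coinduced from the trivial module $\Z$ of $\{\pm1\}$. By Shapiro's
lemma, the generator of $H^2(\{\pm1\},\Z)$ defines an extension
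$K_0\to K\to Q_8$ which does not split over $\{\pm1\}$. This is the only subgroup
of prime order in $Q_8$, so $K$ is torsion-free. Let $K$ act on $P$ through
$Q_8$, and set
\begin{equation*}
G:=P\rtimes K\;,\qquad G':=P\rtimes_\omega K\;.
\end{equation*}
Both groups are torsion-free and polycyclic, of Hirsch length $14+4$. Both
contain $P\times K_0$ as a normal subgroup with quotient $Q_8$. By Theorem
\ref{DEF}, $C^*(G)\cong C^*(G')$.

In both groups, $P\times K_0$ is the largest nilpotent normal subgroup, because
no element outside it acts unipotently on $Z$. Its centre is $Z\times K_0$, and
$K_0$ is the part of this centre fixed by the unique involution of $Q_8$. An
isomorphism $G\to G'$ would therefore induce an isomorphism
$P\rtimes Q_8\to P\rtimes_\omega Q_8$. The latter group would then have a
subgroup of order eight. Such a subgroup maps isomorphically to $Q_8$ and
trivially to $\Z^2$, so it splits $M\rtimes_\omega Q_8$. This contradicts Lemmas
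\ref{SPLIT} and \ref{QUAT}.
\EPf

\subsection{Nilpotent groups of class three}

We now take $n=3$ and a unipotent group $\Phi$. Let $\langle\cdot,\cdot\rangle$
be the symplectic form on $Z$ with $\langle z_i,t_j\rangle=\delta_{ij}$ and
$\langle z_i,z_j\rangle=\langle t_i,t_j\rangle=0$. Its automorphisms preserve
$\Lambda$. Set
\begin{equation*}
E:=\Z z_1\oplus\Z z_2\;,\qquad Y:=E^\perp=E\oplus\Z z_3\oplus\Z t_3\;.
\end{equation*}
Let $\Phi$ be the group of symplectic automorphisms of $Z$ which preserve the
flag $Z\supset Y\supset E\supset0$ and act trivially on its successive
quotients.

\begin{lem}\label{UNI}
For this group $\Phi$, no map $\ell$ satisfies {\rm(\ref{LIFT})}.
\end{lem}
\Pf
For $v\in E$, define endomorphisms of $Z$ by
\begin{equation*}
X_vu:=\langle v,u\rangle z_3+\langle z_3,u\rangle v\;,\quad
X'_vu:=\langle v,u\rangle t_3+\langle t_3,u\rangle v\;,\quad
N_vu:=\langle v,u\rangle v\;.
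\end{equation*}
They lie in the symplectic Lie algebra and have square zero, and their
exponentials belong to $\Phi$. Moreover, $X_vX'_v=N_v=-X'_vX_v$. From
(\ref{FORMS}) one finds $q(k\circ(1+N_v))=q(k)+k(v)^2$, so that
\begin{equation}\label{DN}
d_{1+N_v}\equiv v\pmod{2Z}\;.
\end{equation}

Suppose that $\ell$ exists. The maps $u\mapsto\phi u+\ell_\phi$ form a unipotent
affine representation of $\Phi$. By Mal'cev's correspondence
\cite[Chapter 6]{Se}, a homomorphism between finitely generated torsion-free
nilpotent groups is the exponential of a homomorphism between their rational Lie
algebras. Let $\n$ be the rational Lie algebra of $\Phi$. We obtain a linear map
$L:\n\to Z\otimes\Q$ with
\begin{equation*}
L(XX'-X'X)=XL(X')-X'L(X)\;,\qquad
\ell_{\exp X}=\sum_{m\ge0}\frac{X^m}{(m+1)!}\,L(X)\;.
\end{equation*}
In particular,
\begin{equation*}
2L(N_v)=X_vL(X'_v)-X'_vL(X_v)\;.
\end{equation*}
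This vector lies in $Y\otimes\Q$, where $N_v$ vanishes. Hence
$\ell_{1+N_v}=L(N_v)$. Modulo $\Q z_3+\Q t_3$, it equals $\mu(v)\,v$, where
\begin{equation*}
\mu(v):=\tfrac12\big(\langle z_3,L(X'_v)\rangle-\langle t_3,L(X_v)\rangle\big)
\end{equation*}
is additive in $v$. By (\ref{LIFT}) and (\ref{DN}) we have $\mu(v)\,v\in v+2E$.
Thus $\mu(z_1)$, $\mu(z_2)$ and $\mu(z_1+z_2)$ are all odd integers, which
contradicts additivity.
\EPf

Let $\Phi$ act diagonally on
\begin{equation*}
M_0:=Z\oplus Y\oplus Y\oplus E\;,
\end{equation*}
and identify $Z$ with the first summand. Let $\Gamma\subset GL(M_0)$ be generated
by
\begin{align*}
g_1(u,v,v',c)&:=(u+v,\,v,\,v',\,c)\;,\\
g_2(u,v,v',c)&:=(u+v',\,v,\,v',\,c)\;,\\
g_3(u,v,v',c)&:=(u,\,v+c,\,v',\,c)\;.
\end{align*}
The group $\Gamma$ commutes with $\Phi$ and fixes $Z$ pointwise. Both groups act
faithfully on $M_0$, and trivially on the successive quotients of the flag
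\begin{equation}\label{FLAG}
M_0\;\supset\;Y\oplus E\oplus E\oplus0\;\supset\;E\oplus0\oplus0\oplus0\;\supset\;0\;.
\end{equation}
In particular, they are finitely generated, torsion-free and nilpotent.

\begin{lem}\label{MULT}
Let $P$ be a group containing $M_0\rtimes\Gamma$ in which $Z$ is central. Then an
admissible multiplier exists.
\end{lem}
\Pf
For $i=1,2$, apply Proposition \ref{THREE} with $a=(0,0,0,z_i)$, $b=g_3$ and
$x=g_1$. Here $y=(0,z_i,0,0)$ and $[x,y]=z_i$. So $z_i\simeq1$ in $C^*(P)$, hence
in all its quotients. For $i=3$, apply Proposition \ref{TWO} to
$z_3=[g_1,(0,z_3,0,0)]$ and $t_3=[g_2,(0,0,t_3,0)]$. The hypothesis of
Proposition \ref{EXIST} is thus satisfied.
\EPf

\begin{thm}\label{MAIN}
For every $r\ge1$ there are $r+1$ pairwise non-isomorphic finitely generated
torsion-free nilpotent groups of class three whose $C^*$-algebras are all
isomorphic.
\end{thm}
\Pf
Let $\Delta_1,\dots,\Delta_r$ be copies of $\Phi$, let $\Delta_{r+1}:=\Gamma$,
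and let $\Delta$ be the product of these groups. Consider the $\Delta$-module
\begin{equation*}
M:=M_1\oplus\dots\oplus M_r\;\oplus\;W_1\oplus\dots\oplus W_{r+1}\;.
\end{equation*}
Here $M_s$ is a copy of $M_0$ on which $\Delta_s\times\Gamma$ acts as above, and
$W_j$ is a sum of $\nu_j$ copies of $M_0$ on which $\Delta_j$ acts as above. In
each case the remaining factors of $\Delta$ act trivially. The $W_j$ serve only
to make certain subgroups characteristic. Writing $h$ for the Hirsch length, we
choose $\nu_1<\dots<\nu_{r+1}$ successively so that
\begin{equation}\label{NU}
\nu_j>h(\Delta)+r\rk M_0+\sum_{i<j}\rk W_i\;.
\end{equation}

Set $G_{r+1}:=M\rtimes\Delta$. For $1\le s\le r$ we can write
$G_{r+1}=P_s\rtimes\Delta_s$, where $P_s:=M\rtimes\prod_{j\ne s}\Delta_j$. The
copy of $Z$ in $M_s$ is central in $P_s$. Using this copy, define
\begin{equation*}
G_s:=P_s\rtimes_\omega\Delta_s\;.
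\end{equation*}
Lemma \ref{MULT} and Theorem \ref{DEF} give $C^*(G_s)\cong C^*(G_{r+1})$.

The group $G_{r+1}$ acts faithfully on $M$ by affine maps, hence linearly on
$M\oplus\Z$. By (\ref{FLAG}), this action is unitriangular for a flag of length
four. So $G_{r+1}$ is finitely generated, torsion-free and nilpotent of class at
most three. The same holds for $G_s$, which embeds in
$\frac12M\rtimes\Delta\cong G_{r+1}$ through
$(p,\phi)\mapsto p\cdot\frac12d_\phi\cdot\phi$. The class is exactly three, since
$z_1$ is a triple commutator in $M_0\rtimes\Gamma$.

It remains to tell these groups apart. Fix $1\le s\le r+1$. The group $G_s$ is an
extension of $\Delta$ by the module $M$. For $1\le j\le r+1$, let $G_s^j$ be the
preimage in $G_s$ of $\Delta_1\times\dots\times\Delta_{j-1}$, so that $G_s^1=M$.
For $g\in G_s$ with centralizer $C(g)$, set $\br(g):=h(G_s)-h(C(g))$. We claim
that
\begin{equation}\label{CHAR}
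G_s^j=\{g\in G_s\;:\;\br(g)<\nu_j\}\;.
\end{equation}
If $g\in G_s^j$, then $g$ centralizes $W_j\oplus\dots\oplus W_{r+1}$, and
$\br(g)<\nu_j$ by (\ref{NU}). Otherwise, $g$ has a non-trivial component in some
$\Delta_i$ with $i\ge j$. Its fixed sublattice in each copy of $M_0$ inside $W_i$
then has positive corank. Hence
\begin{equation*}
h(C(g))\;\le\;h(C(g)\cap W_i)+h(G_s/W_i)\;\le\;h(G_s)-\nu_i\;,
\end{equation*}
and $\br(g)\ge\nu_j$. This proves (\ref{CHAR}).

Now let $s<s'$. By (\ref{CHAR}), an isomorphism $G_s\to G_{s'}$ would carry $M$
onto $M$ and $G_s^{s+1}$ onto $G_{s'}^{s+1}$. The group
$G_{s'}^{s+1}=M\rtimes(\Delta_1\times\dots\times\Delta_s)$ splits over $M$. So
$G_s^{s+1}$ would split over $M$, and so would its subgroup
$M\rtimes_\omega\Delta_s$. This contradicts Lemmas \ref{SPLIT} and \ref{UNI}.
\EPf

\begin{rmk}
{\rm (i) By \cite{ER}, class three cannot be replaced by class two in Theorem
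\ref{MAIN}. Theorem \ref{VIRT} shows that the rigidity in class two does not
extend to torsion-free finite extensions either.

\noindent (ii) The groups in each of our families are commensurable. We do not
decide whether the $C^*$-algebra of a finitely generated torsion-free nilpotent
group determines its Mal'cev completion.}
\end{rmk}

\end{document}
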